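\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newcommand{\q}{\mathtt{q}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SkCat}{\mathrm{SkCat}}
\newcommand{\SkMod}{\mathrm{SkMod}}
\newcommand{\SkAlg}{\mathrm{SkAlg}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eN}{\mathrm{e}_N}
\newcommand{\modu}{\textrm{-mod}}
\newcommand{\ot}{\otimes}
\newcommand{\pair}[2]{\langle #1,#2^\vee\rangle}
\DeclareMathOperator{\Dist}{Dist}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Rep}{Rep}

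\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Skeins on closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group. We prove that the modules over the
$G$-skein category of a closed surface admit a compact projective generator
whenever the quantum parameter is not a root of unity. This is the Categorical
Finiteness Conjecture of Gunningham, Jordan and Vazirani, who established it for
$\GL_N$ and $\SL_N$ on the torus.

In genus $g\geq2$ we find the optimal size of a generator. Its weights can be
taken in the Weyl polytope of $(2g-2)\rho$, and at generic parameter the weight
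$(2g-2)\rho$ cannot be avoided. For $\GL_N$ and $\SL_N$ this says that exactly
$(g-1)N(N-1)$ strands are needed. The upper bound comes from the action of a
surface braid group on a minimal type of a module. The lower bound comes from
handlebody skein modules for unrolled quantum groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Skein theory extends the graphical calculus of a quantum group from the ball to
all oriented manifolds of dimension at most three. It assigns a vector space
$\SkMod_G(Y)$ to a 3-manifold and a linear category $\SkCat_G(\Sigma)$ to a
surface, and these obey the gluing laws of a topological field theory
\cite{Walker,Cooke}. When $Y$ is closed and the quantum parameter $\q$ is
generic, $\SkMod_G(Y)$ is finite-dimensional. This was conjectured by Witten and
proved in \cite{GJS}.

Gunningham, Jordan and Vazirani proposed an analogue for surfaces. Each
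finite-dimensional representation $W$ of the quantum group defines a compact
projective object $\Dist_W$ of $\SkCat_G(\Sigma)\modu$, and this infinite family
generates. Their Categorical Finiteness Conjecture \cite[Conjecture 1.8]{GJV}
predicts that one compact projective object suffices when $\Sigma$ is closed and
$\q$ is generic. They proved this for $\Sigma=T^2$ and $G=\GL_N,\SL_N$ by means
of double affine Hecke algebras, and they report that Detcherry and Jordan have
proved it for $\SL_2$ in every genus \cite[Remark 1.10]{GJV}. The same cases are
listed as known in \cite[Remark 6.12]{Bai}. The analogous statement for
equivariant $\mathcal D$-modules is a theorem of Bellamy, Gunningham and Raskin
\cite{BGR}.

In this paper we prove the conjecture for every connected reductive group, every
genus, and every $\q$ which is not a root of unity. In genus at least two we also
determine how large a generator has to be.

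The main tool is the surface braid group. In the spirit of Vogan's minimal
$K$-types \cite{Vogan}, we consider a smallest irreducible representation
$V_\lambda$ on which a given module is nonzero. If we split a $V_\lambda$-strand
into several strands, then all crossings act on the module by scalars. The braid
group therefore acts through a Heisenberg group, a quotient familiar from
\cite{BGG}. On a closed surface the defining relation of this quotient forces a
certain power of $\q$ to equal $1$, and this bounds $\lambda$.

\medskip

We state the results beginning with the most concrete. Throughout, $\Sigma_g$ is
the closed connected oriented surface of genus $g$, and \textbf{generic} means
transcendental over $\Q$.

\subsection{The relative skein algebras for $\GL_N$ and $\SL_N$}

Let $V$ be the defining representation. For $\SL_N$ put $U_n=V^{\ot n}$. For
$\GL_N$ assume that $N$ divides $n$, and put $U_n=V^{\ot n}\ot\det^{-n/N}$. The
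relative skein algebra is $\SkAlg_{G,n}(\Sigma_g)=\End(\Dist_{U_n})$. For
$n\geq N$ it contains the antisymmetrizer $\eN$ on the first $N$ strands.

\begin{theorem}\label{thm:typeA}
Let $g,N\geq2$, let $n_0=(g-1)N(N-1)$, and suppose that $\q$ is not a root of
unity.
\begin{enumerate}
\item For $G=\GL_N$ and $n\geq n_0$, the object $\Dist_{U_n}$ generates
$\SkCat_G(\Sigma_g)\modu$.
\item For $G=\SL_N$ and $n\geq n_0$, the object
$\Dist_{U_{n-N+1}}\oplus\cdots\oplus\Dist_{U_n}$ generates
$\SkCat_G(\Sigma_g)\modu$.
\item For either group and $n>n_0$, the two-sided ideal generated by $\eN$ is all
of $\SkAlg_{G,n}(\Sigma_g)$.
\end{enumerate}
If $\q$ is generic, then the conclusions of (1) and (2) fail for all $n<n_0$, and
that of (3) fails for $n=n_0$.
\end{theorem}

For $g=1$ we have $n_0=0$, and the corresponding statements are
\cite[Theorems 1.5 and 1.12]{GJV}. Those results show that the empty object
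generates the $\GL_N$-skein category of the torus. By Theorem \ref{thm:typeA}
this fails in every higher genus.

\subsection{The skein category of $\Sigma_g$}

Let $G$ be connected reductive, with character lattice $X$, roots $\Phi$ and
simple roots $\alpha_1,\dots,\alpha_r$. Let $\varpi_i\in\Q\Phi$ be the fundamental
weights and $\rho$ their sum. Let $n_i$ be the least positive integer for which
some $\nu\in X$ satisfies $\pair{\nu}{\alpha_j}=n_i\delta_{ij}$ for all $j$. If
$[G,G]$ is simply connected then every $n_i$ is $1$.

Define $S_g$ to be the set of dominant $\lambda\in X\cap\Q\Phi$ such that, for
each $i$,
\begin{equation}\label{eq:Sg}
\pair{\lambda}{\alpha_i}<2n_i\qquad\text{or}\qquad
\bigl(\lambda-(2g-2)\rho,\varpi_i\bigr)=0 .
\end{equation}

\begin{theorem}[Categorical finiteness]\label{thm:finite}
Let $g\geq0$, and suppose that $\q$ is not a root of unity. Then $S_g$ has at most
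$\prod_i(2n_i+1)$ elements, and
\[
P=\bigoplus_{\lambda\in S_g}\Dist_{V_\lambda}
\]
is a compact projective generator of $\SkCat_G(\Sigma_g)\modu$. Hence
$\SkCat_G(\Sigma_g)$ is Morita equivalent to $\End(P)$.
\end{theorem}

The bound on the number of summands does not depend on the genus. It equals $3^r$
when $[G,G]$ is simply connected. Since the skein category of a disjoint union is
a tensor product, the conjecture follows for disconnected surfaces too.

Let $\Pi_g$ be the convex hull of the Weyl orbit of $(2g-2)\rho$. For $g\geq2$ it
is the smallest possible weight polytope of a generator.

\begin{theorem}\label{thm:polytope}
Let $G$ be connected reductive and let $g\geq2$.
\begin{enumerate}
\item If $\q$ is not a root of unity, then the sum of the $\Dist_{V_\lambda}$ over
the dominant $\lambda\in X\cap\Pi_g$ generates $\SkCat_G(\Sigma_g)\modu$.
\item If $\q$ is generic and $\Dist_W$ generates, then $(2g-2)\rho$ is a weight of
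$W$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:3mfd}
Suppose that $\q$ is not a root of unity, and that $\Sigma_g$ is embedded in the
interior of an oriented 3-manifold $Y$. Then $\SkMod_G(Y)$ is spanned by ribbon
graphs which cross $\Sigma_g$ in a single ribbon, colored by some $V_\lambda$ with
$\lambda\in S_g$. For $g\geq2$ one may instead require $\lambda\in\Pi_g$.
\end{corollary}

\subsection{Minimal types}

A dominant weight $\lambda$ is a \textbf{type} of a module $M$ if
$\Hom(\Dist_{V_\lambda},M)\neq0$. A \textbf{minimal type} is a type which is
minimal in the dominance order.

For $I\subset\{1,\dots,r\}$, let $\Phi_I$ be the root system spanned by the
$\alpha_i$ with $i\in I$, and let $\rho_I$ be half the sum of its positive roots.
Define $S_g^-$ to be the set of dominant $\kappa\in X\cap\Q\Phi$ such that, for
some $I$,
\begin{equation}\label{eq:Sminus}
\pair{\kappa}{\alpha}\leq1\ \text{ for all }\alpha\in\Phi_I,\qquad
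\bigl(\kappa-(2g-2)\rho,\varpi_j\bigr)=0\ \text{ for all }j\notin I .
\end{equation}
For $g\geq2$ this set contains the $2^r$ distinct weights $(2g-2)(\rho-\rho_I)$.

\begin{theorem}\label{thm:types}
Consider modules over $\SkCat_G(\Sigma_g)$.
\begin{enumerate}
\item If $\q$ is not a root of unity, then every minimal type of every module lies
in $S_g$.
\item If $\q$ is generic and $g\geq2$, then each $\kappa\in S_g^-$ is a type of
some module all of whose types are $\geq\kappa$.
\end{enumerate}
\end{theorem}

For $\SL_2$ and $g\geq2$ the two sets coincide, so at generic $\q$ the minimal
types are exactly the colors $0$, $1$ and $2g-2$. In higher rank there is a gap
between the two sets, which we have not closed.

\begin{conjecture}
For $g\geq2$ and generic $\q$, every minimal type lies in $S_g^-$.
\end{conjecture}

For $\SL_3$ the only undecided weight is that of the adjoint representation. We
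also note that for $\GL_N$ and $\SL_N$ on the torus, the generators of \cite{GJV}
are in general smaller than the one in Theorem \ref{thm:finite}.

\subsection{Outline}
Sections \ref{sec:skein} and \ref{sec:braids} collect what we need about skeins
and surface braids. Section \ref{sec:types} proves Theorems \ref{thm:finite} and
\ref{thm:types}(1). Section \ref{sec:cover} proves Theorem \ref{thm:polytope}(1).
Section \ref{sec:lower} proves the lower bounds, Theorems \ref{thm:types}(2) and
\ref{thm:polytope}(2). Section \ref{sec:apps} deduces Corollary \ref{cor:3mfd} and
Theorem \ref{thm:typeA}.

\section{Preliminaries on skein theory}\label{sec:skein}

\subsection{Quantum groups}
Let $Q=\Z\Phi$. We write $\mu\leq\lambda$ if $\lambda-\mu$ is a sum of positive
roots. Fix a Weyl-invariant positive definite rational form $(\ ,\ )$ on $X\ot\Q$
for which the short roots of each simple factor have squared length $2$. Put
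$\widetilde X=X+\sum_i\Z\varpi_i$, and choose $d\geq1$ with
$d(\widetilde X,\widetilde X)\subset\Z$.

The ground field $\K$ has characteristic zero. We fix $v\in\K^\times$, not a root
of unity, and write $\q=v^d$ and $\q^x=v^{dx}$. Let $\cA=\Rep_\q(G)$ be the ribbon
category of finite-dimensional type 1 modules with weights in $X$ \cite{Lusztig}.
It is semisimple, and its simple objects $V_\lambda$ have the classical characters
and nonzero quantum dimensions. On highest weight vectors the braiding and twist
are
\begin{equation}\label{eq:ribbon}
c(v_\nu\ot v_\eta)=\q^{(\nu,\eta)}\,v_\eta\ot v_\nu,\qquad
\theta(v_\nu)=\q^{(\nu,\nu+2\rho)}\,v_\nu .
\end{equation}

\subsection{Skein categories and their modules}
Our conventions are those of \cite[\S2]{GJV}. Write $\Sigma=\Sigma_g$ and
$\cS=\SkCat_G(\Sigma)$. The objects of $\cS$ are finite configurations of framed
points of $\Sigma$ labelled by objects of $\cA$. The morphisms are linear
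combinations of $\cA$-colored ribbon graphs in $\Sigma\times[0,1]$, modulo the
relations which hold in $\cA$ inside a ball.

A fixed disk $\DD\subset\Sigma$ gives a linear functor $\cA\to\cS$,
$W\mapsto\Dist_W$. Several labelled points on the $x$-axis of $\DD$ are identified
with $\Dist$ of their tensor product, and every object of $\cS$ is isomorphic to
some $\Dist_W$. Since $\cA$ is graded by $X/Q$, there are no nonzero morphisms
between $\Dist_{V_\lambda}$ and $\Dist_{V_\mu}$ unless $\lambda-\mu\in Q$.

A \textbf{module} is a linear functor $M\colon\cS^{\mathrm{op}}\to\mathrm{Vect}$.
We identify each object with the module it represents, which is compact
projective. We write $M(W)$ for $M(\Dist_W)=\Hom(\Dist_W,M)$. This is additive in
$W$, so a nonzero module has a type. It then has a minimal type, because only
finitely many dominant weights lie below a given one.

For a set $S$ of dominant weights, let $\cJ_S$ be the ideal of $\cS$ spanned by
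the morphisms which factor through some $\Dist_{V_\lambda}$ with $\lambda\in S$.

\begin{lemma}\label{lem:ideal}
The identity of an object $x$ lies in $\cJ_S$ if and only if $M(x)=0$ for every
module $M$ having no type in $S$.
\end{lemma}

\begin{proof}
The ideal $\cJ_S$ acts by zero on every such module. Conversely, the module
$\Hom(-,x)/\cJ_S$ has no type in $S$, and it vanishes at $x$ only if
$\id_x\in\cJ_S$.
\end{proof}

\subsection{Handlebodies}
We need the following case of Walker's gluing formula \cite{Walker}. A proof for
arbitrary ribbon categories is contained in the main theorem of \cite{RST}.

\begin{proposition}\label{prop:handlebody}
Let $\cB$ be a ribbon category and $H$ a handlebody of genus $h$. Take a labelling
of $\partial H$ whose labels have tensor product $U$. Cutting along $h$ meridian
disks which miss the labels gives an isomorphism
\[
\SkMod_\cB(H;U)\cong\int^{Y_1,\dots,Y_h\in\cB}
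\Hom_\cB\bigl(U,\,Y_1\ot Y_1^*\ot\cdots\ot Y_h\ot Y_h^*\bigr).
\]
\end{proposition}

Here $Y_i$ is the tensor product of the colors passing through the $i$th disk. If
$\cB$ is graded by an abelian group, then the coend splits according to the
degrees of the $Y_i$. Over a semisimple graded piece it is a direct sum over the
simple objects.

\section{Preliminaries on surface braid groups}\label{sec:braids}

Place three points $x_1,x_2,x_3$ in order on the $x$-axis of $\DD$. Let $\Br$ be
the two-strand braid group of $\Sigma\setminus\{x_3\}$, based at $\{x_1,x_2\}$.
Call a rotation of $\DD$ \textbf{positive} if a half turn of two ribbons in that
direction evaluates to the braiding $c$. A full positive turn of one ribbon then
evaluates to $\theta$, as expressed by the axiom
$\theta_{W\ot W'}=c_{W',W}c_{W,W'}(\theta_W\ot\theta_{W'})$.

Let $\sigma\in\Br$ be the positive half turn exchanging $x_1$ and $x_2$. Let
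$\tau\in\Br$ be the braid in which $x_2$ travels once positively around $x_3$.

\begin{lemma}\label{lem:heis}
In any quotient of $\Br$ in which $\sigma$ is central, $\tau=\sigma^{-2g-2}$.
\end{lemma}

\begin{proof}
For $g=0$ the surface $\Sigma\setminus\{x_3\}$ is a plane and $\tau=\sigma^{-2}$
already in $\Br$.

Let $g\geq1$. Bellingeri's presentation of the three-strand braid group of
$\Sigma$ \cite[Theorem 1.2]{Bellingeri} has as generators the half turns
$\sigma_1,\sigma_2$ and braids $a_k,b_k$, $1\leq k\leq g$, in which only the first
point moves. Its relations (R4) and (TR) read
\[
\sigma_1^{-1}a_k\sigma_1^{-1}b_k=b_k\sigma_1^{-1}a_k\sigma_1,\qquad
\prod_{k=1}^g a_kb_k^{-1}a_k^{-1}b_k=\sigma_1\sigma_2^2\sigma_1 .
\]
Since $\pi_2(\Sigma)=0$, the Fadell--Neuwirth fibration shows that $\Br$ embeds in
this group. So these relations hold in $\Br$, with $\sigma_1=\sigma$ and
$\sigma_2^2=\tau$. (The opposite convention for half turns inverts both $\sigma$
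and $\tau$, which does not affect the claim.)

If $\sigma$ is central, the first relation becomes $a_kb_k=\sigma^2b_ka_k$, so
that $a_kb_k^{-1}a_k^{-1}b_k=\sigma^{-2}$. The second becomes
$\sigma^{-2g}=\sigma^2\tau$.
\end{proof}

Braids have to be framed before they act on the skein category. This brings in the
Euler characteristic.

\begin{lemma}\label{lem:framing}
For $W,W'\in\cA$ there is a homomorphism
$\phi\colon\Br\to\Aut_\cS(\Dist_{W\ot W\ot W'})$ with
\[
\phi(\sigma)=c_{W,W}\ot\id,\qquad
\phi(\tau)=(\id\ot c_{W',W}c_{W,W'})\circ(\id\ot\theta_W^{\,2-2g}\ot\id).
\]
\end{lemma}

\begin{proof}
Choose a nowhere vanishing vector field on $\Sigma\setminus\{x_3\}$ which equals
$\partial_x$ on a smaller disk containing $x_1$ and $x_2$. Given a braid, frame
its two strands by this field and color them by $W$. Add a vertical ribbon at
$x_3$ colored by $W'$. This construction respects isotopy and stacking, so it
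defines $\phi$, and the formula for $\phi(\sigma)$ is clear.

By the Poincar\'e--Hopf theorem the field has index $2-2g$ at $x_3$. Hence, while
$x_2$ travels once positively around $x_3$, its framing makes $2-2g$ positive
turns relative to the constant framing of $\DD$. This gives the formula for
$\phi(\tau)$.
\end{proof}

\section{Minimal types of skein modules}\label{sec:types}

The following proposition is the source of all our upper bounds.

\begin{proposition}\label{prop:key}
Let $\lambda$ be a minimal type of a module $M$. Suppose that $\nu\in X$ and
$\eta=\lambda-2\nu$ are both dominant. Then
\[
\bigl(\nu,\lambda-(2g-2)\rho\bigr)=0 .
\]
\end{proposition}

\begin{proof}
Let $U=V_\nu\ot V_\nu\ot V_\eta$. It is the direct sum of one copy of $V_\lambda$
and of modules $V_\mu$ with $\mu<\lambda$. By minimality $M$ vanishes on the
latter, so $M(U)=M(V_\lambda)\neq0$.

Let $B$ be the quotient of $\End_\cS(\Dist_U)$ by the annihilator of $M(U)$. This
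is a nonzero algebra. The image in $B$ of any $f\in\End_\cA(U)$ is the scalar by
which $f$ acts on $V_\lambda$, that is, on $v_\nu\ot v_\nu\ot v_\eta$. By
\eqref{eq:ribbon} and Lemma \ref{lem:framing}, in $B$ we have
\[
\phi(\sigma)=\q^{(\nu,\nu)},\qquad
\phi(\tau)=\q^{2(\nu,\eta)+(2-2g)(\nu,\nu+2\rho)} .
\]
In particular $\phi(\sigma)$ is central in $B$. Lemma \ref{lem:heis} now gives
$\q^E=1$, where
\begin{align*}
E&=(2g+2)(\nu,\nu)+2(\nu,\eta)+(2-2g)(\nu,\nu+2\rho)\\
&=4(\nu,\nu)+2(\nu,\eta)-2(2g-2)(\nu,\rho)
=2\bigl(\nu,\lambda-(2g-2)\rho\bigr).
\end{align*}
As $\q$ is not a root of unity, $E=0$.
\end{proof}

\begin{remark}
In \cite[\S7]{GJV}, objects of nonzero degree in the $\GL_N$-skein category of the
torus are shown to vanish by using the scalar braiding of the determinant. In the
proof above, minimality lets $V_\nu$ play that role although it is not invertible.
Conventions which change $c$ or $\theta$ by signs, such as that of the Kauffman
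bracket, give the same conclusion.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:types}(1)]
Let $\lambda$ be a minimal type. If $\nu\in X$ is orthogonal to all roots, then
$\nu$ and $\lambda-2\nu$ are dominant, so $(\nu,\lambda)=0$ by Proposition
\ref{prop:key}. Such $\nu$ span the orthogonal complement of $\Q\Phi$, and
therefore $\lambda\in\Q\Phi$.

Suppose that $\pair{\lambda}{\alpha_i}\geq2n_i$. Choose $\nu\in X$ with
$\pair{\nu}{\alpha_j}=n_i\delta_{ij}$. Then $\nu$ and $\lambda-2\nu$ are dominant,
and $\nu-n_i\varpi_i$ is orthogonal to $\Q\Phi$. Proposition \ref{prop:key} gives
$(\varpi_i,\lambda-(2g-2)\rho)=0$. Thus \eqref{eq:Sg} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
For $\lambda\in S_g$, let $I$ be the set of $i$ with
$\pair{\lambda}{\alpha_i}<2n_i$. The $\alpha_i$ with $i\in I$ and the $\varpi_j$
with $j\notin I$ form a basis of $\Q\Phi$. So by \eqref{eq:Sg}, $\lambda$ is
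determined by $I$ and the integers $\pair{\lambda}{\alpha_i}$ for $i\in I$. There
are $\prod_i(2n_i+1)$ choices for these data.

Hence $P$ is a finite sum of compact projective objects. A nonzero module $M$ has
a minimal type, which lies in $S_g$, and so $\Hom(P,M)\neq0$.
\end{proof}

\section{The weight polytope of a generator}\label{sec:cover}

In this section $g\geq2$, and we prove Theorem \ref{thm:polytope}(1).

\begin{lemma}\label{lem:polytope}
Let $\lambda\in\Q\Phi$ be dominant. Suppose that $\pair{\lambda}{\alpha_i}\leq2$
for $i\in I$, and that $(\lambda-(2g-2)\rho,\varpi_j)=0$ for $j\notin I$. Then
$\lambda\in\Pi_g$.
\end{lemma}

\begin{proof}
The weight $(2g-2)\rho-\lambda$ lies in $\Q\Phi_I$, and it is dominant for
$\Phi_I$ because $2g-2\geq2$. So it is a nonnegative rational combination of
simple roots. For dominant $\lambda$ this is equivalent to $\lambda\in\Pi_g$.
\end{proof}

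If $[G,G]$ is simply connected, the lemma gives $S_g\subset\Pi_g$, and we are
done. For general $G$ we pass to the finite cover $\widetilde G$ with character
lattice $\widetilde X$, whose derived group is simply connected. The category
$\widetilde\cA=\Rep_\q(\widetilde G)$ is graded by the finite group
$\Gamma=\widetilde X/X$, and $\cA$ is its degree zero part. Let $\widetilde S_g$
be the set \eqref{eq:Sg} for $\widetilde G$.

\subsection{A punctured skein category}
Fix a point $p\in\Sigma\setminus\DD$. Let $\widetilde\cS$ be the quotient of
$\SkCat_{\widetilde G}(\Sigma\setminus\{p\})$ by the relations which allow a ribbon
colored by an object of $\cA$ to pass through the line $\{p\}\times[0,1]$. Types
and the ideals $\cJ_S$ are defined for $\widetilde\cS$ as before, and Lemma
\ref{lem:ideal} still holds.

\begin{lemma}\label{lem:tildetypes}
Every minimal type of an $\widetilde\cS$-module lies in $\widetilde S_g$.
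\end{lemma}

\begin{proof}
Let $W\in\widetilde\cA$ be simple, and let $z$ be a small $W$-colored circle around
$p$, divided by the quantum dimension of $W$. It slides along $\{p\}\times[0,1]$,
so it is central. Since $W^{\ot|\Gamma|}\in\cA$, we have $z^{|\Gamma|}=1$.

Consider a $W$-colored ribbon passing on the left of $p$. Insert the circle,
oriented so that its left half runs antiparallel to the ribbon. These two arcs
together carry the color $W\ot W^*\in\cA$, so they may be moved to the right of
$p$. The circle then bounds a disk and can be removed. Thus a $W$-colored ribbon
passes through the line at the cost of a factor $z^{\pm1}$.

Now repeat the proof of Proposition \ref{prop:key} with $W=V_\nu$, using braids in
the complement of a thin disk containing $x_3$ and $p$. The braid group is still
$\Br$, and $\phi(\sigma)$ is unchanged. The braid $\tau$ now encircles $p$ as well
as $x_3$, so $\phi(\tau)$ is multiplied by $z^{\pm1}$. We obtain
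$\q^{E|\Gamma|}=1$, and again $E=0$. The proof of Theorem \ref{thm:types}(1) then
applies without change.
\end{proof}

A ribbon graph with homogeneous colors and with boundary labels in $\cA$ is a
1-cycle with coefficients in $\Gamma$. Hence the morphisms of $\widetilde\cS$
between objects labelled in $\cA$ are graded by
$H_1(\Sigma\setminus\{p\};\Gamma)=H_1(\Sigma;\Gamma)$. Composition adds degrees.

\begin{lemma}\label{lem:degreezero}
There is a linear functor from the subcategory of $\widetilde\cS$ formed by the
objects $\Dist_W$, $W\in\cA$, and the morphisms of degree zero, to $\cS$, which
sends $\Dist_W$ to $\Dist_W$.
\end{lemma}

\begin{proof}
Remove a small open disk around $p$ and take the product with $[0,1]$. The result
is a handlebody $H$ of genus $2g$. Fix boundary labels in $\cA$. In Proposition
\ref{prop:handlebody} for $\widetilde\cA$, the degree zero part is the part where
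all $Y_i$ lie in $\cA$. So it is the $\cA$-skein module of $H$.

This identifies the degree zero morphisms of
$\SkCat_{\widetilde G}(\Sigma\setminus\{p\})$ with the morphisms of
$\SkCat_G(\Sigma\setminus\{p\})$, which map to $\cS$. It remains to check the
additional relations of degree zero. Each is obtained from a degree zero skein in
$H$, with two extra boundary points labelled in $\cA$, by joining those points on
the two sides of $p$. That skein is a combination of $\cA$-colored graphs, so the
relation holds in $\cS$.
\end{proof}

\subsection{Splitting off minuscule strands}
For a simple root system, the weight lattice modulo the root lattice is generated
by at most two minuscule fundamental weights. So we can fix a set $K$ of minuscule
nodes, at most two in each component of the Dynkin diagram, such that the
$\varpi_k$ with $k\in K$ generate $\Gamma$.

\begin{lemma}\label{lem:minuscule}
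For each $\lambda\in\widetilde S_g$ there is a dominant $\eta\in\widetilde X$ such
that
\[
T_\lambda=V_\eta\ot\bigotimes_{k\in K}V_{\varpi_k}
\]
contains $V_\lambda$ and has all its weights in $\Pi_g$.
\end{lemma}

\begin{proof}
Call the integers $\pair{\mu}{\alpha_j}$ the labels of $\mu$. Given a dominant
$\mu$ and $k\in K$, let $J$ be the set of nodes in the component of $k$ at which
$\mu$ has label zero. Let $w$ be the longest element of the Weyl group of
$\Phi_J$, and put $\mu'=\mu-w\varpi_k$.

The root $w\alpha_j$ is negative for $j\in J$ and positive otherwise. Since
$\varpi_k$ is minuscule, in passing from $\mu$ to $\mu'$ the labels in $J$ become
$0$ or $1$, and the other labels in that component drop by $0$ or $1$. The
remaining labels do not change. So $\mu'$ is dominant. By the tensor product rule
for minuscule representations, $V_\mu\subset V_{\mu'}\ot V_{\varpi_k}$. Also
$\mu'+\varpi_k-\mu\in\Z\Phi_J$.

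Start from $\lambda$, apply this step once for each $k\in K$, and call the result
$\eta$. Then $V_\lambda\subset T_\lambda$. Let $I$ be the set of nodes at which
$\lambda$ has label at most $1$. The labels in $I$ stay at most $1$. A label
outside $I$ starts at $2$ or more, and drops at most once before the last step in
its component. Hence $J\subset I$ at every step.

It follows that the highest weight $\lambda'=\eta+\sum_{k\in K}\varpi_k$ of
$T_\lambda$ satisfies $\lambda'-\lambda\in\Z\Phi_I$, and has labels at most $2$ on
$I$. Lemma \ref{lem:polytope} gives $\lambda'\in\Pi_g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:polytope}(1)]
Let $W\in\cA$. By Lemmas \ref{lem:ideal}, \ref{lem:tildetypes} and
\ref{lem:minuscule}, in $\widetilde\cS$ we can write
\[
\id_{\Dist_W}=\sum_jf_j\circ h_j,\qquad
h_j\colon\Dist_W\to\Dist_{T_{\lambda_j}},\quad
f_j\colon\Dist_{T_{\lambda_j}}\to\Dist_W,
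\]
with $\lambda_j\in\widetilde S_g$. Only terms with $T_{\lambda_j}\in\cA$ can be
nonzero. Taking the degree zero part, we may assume that $f_j$ and $h_j$ are
homogeneous of opposite degrees.

Carrying the $V_{\varpi_k}$-strand of $T_{\lambda_j}$ around a loop $\gamma$ gives
an automorphism of degree $[\gamma]\ot\varpi_k$. These degrees generate
$H_1(\Sigma;\Gamma)$, so $\Dist_{T_{\lambda_j}}$ has automorphisms of every
degree. Replacing $(f_j,h_j)$ by $(f_jb_j,b_j^{-1}h_j)$ for a suitable
automorphism $b_j$, we make both factors of degree zero.

Lemma \ref{lem:degreezero} now transports the identity to $\cS$. The constituents
of $T_{\lambda_j}$ have highest weights in $X\cap\Pi_g$. So a module with no type
in $\Pi_g$ vanishes on every $W$.
\end{proof}

\section{Skein modules from roots of unity}\label{sec:lower}

In this section $g\geq2$. We construct modules with prescribed types at roots of
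unity, and use them to rule out identities at generic $\q$. This strategy goes
back to Gilmer and Masbaum \cite{GM}, who used semisimple quantum invariants. Our
modules are skein-theoretic versions of the graded state spaces of
\cite{BCGP,DGP}.

\subsection{Unrolled quantum groups}
Let $\ell>1$ be prime to $6d$. Let $\zeta$ be the primitive $\ell$th root of unity
with $\zeta^d=e^{2\pi i/\ell}$. We use the following facts \cite{GP} (see also
\cite{DGP,Rupert}).

\begin{proposition}\label{prop:unrolled}
The finite-dimensional weight modules of the unrolled restricted quantum group at
$e^{2\pi i/\ell}$ form a ribbon category. The pivotal element is
$K_{2\rho}^{1-\ell}$. The $R$-matrix has Cartan part $e^{2\pi i(\mu,\nu)/\ell}$ and
is truncated to degree less than $\ell$ in each root vector.

For generic $\xi\in X\ot\C$, the modules with weights in $\xi+X$ form a semisimple
category. Its simple objects are the Verma modules $Z_\mu$, $\mu\in\xi+X$, with
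characters
\[
\operatorname{ch}Z_\mu=e^\mu\prod_{\alpha>0}
\bigl(1+e^{-\alpha}+\cdots+e^{-(\ell-1)\alpha}\bigr).
\]
\end{proposition}

The references treat simple Lie algebras. The reductive case follows by taking the
tensor product over the simple factors and the center.

Fix such a $\xi$, outside $X\ot\Q$. Let $\cB=\bigoplus_{k\in\Z}\cB_k$, where
$\cB_k$ consists of the modules with weights in $k\xi+X$. We make one adjustment
to the ribbon structure. The ratio
$\beta(\mu,\nu)=\zeta^{d(\mu,\nu)}e^{-2\pi i(\mu,\nu)/\ell}$ is a symmetric
bicharacter of $X/Q$. Extend it trivially on $\xi$, and multiply the braiding by
$\beta(\mu,\nu)$ and the twist by $\beta(\mu,\mu)$. This preserves the ribbon
axioms, and the Cartan part of the braiding on $\cB_0$ becomes
$\zeta^{d(\mu,\nu)}$.

Let $R=\Q[v^{\pm1}]$, with $v$ an indeterminate. Let $\cA_R$ be the ribbon category
of $X$-graded modules over Lusztig's integral form which are free of finite rank
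over $R$ \cite{Lusztig}. It contains the Weyl modules $\Delta_\lambda$. Under the
specialization $v\mapsto\zeta$ the $R$-matrix truncates, and $K_{2\rho}^\ell$ acts
trivially. So specialization is a ribbon functor $\cA_R\to\cB_0$, and it preserves
characters.

\subsection{The handlebody module}
Let $H$ be a handlebody bounded by $\Sigma$. For $U\in\cB_0$, let $L(U)$ be the
summand of $\SkMod_\cB(H;U)$ in which the total degree through each meridian disk
is $1$. Attaching a $\cB_0$-colored skein in a collar of $\Sigma$ preserves these
degrees. So $L$ is a module over $\SkCat_{\cB_0}(\Sigma)$. Put
\[
\Omega=\Bigl\{\sum_{\alpha>0}m_\alpha\alpha\ :\ m_\alpha\in\Z,\
|m_\alpha|\leq(g-1)(\ell-1)\Bigr\}.
\]

\begin{lemma}\label{lem:L}
We have $L(U)\neq0$ if and only if $U$ has a weight in $\Omega$.
\end{lemma}

\begin{proof}
By Propositions \ref{prop:handlebody} and \ref{prop:unrolled}, $L(U)$ is the direct
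sum over $\mu_1,\dots,\mu_g\in\xi+X$ of the spaces
\[
\Hom(U,Z_{\mu_1}\ot Z_{\mu_1}^*\ot Y)\cong\Hom(Z_{\mu_1}\ot U,Z_{\mu_1}\ot Y),
\qquad Y=\bigotimes_{i=2}^gZ_{\mu_i}\ot Z_{\mu_i}^* .
\]
The objects $Z_{\mu_1}\ot U$ and $Z_{\mu_1}\ot Y$ lie in the semisimple category
$\cB_1$. Comparing characters, $Z_{\mu_1}\ot U$ contains $Z_{\mu_1+\nu}$ with
multiplicity the dimension of the weight space $U[\nu]$, and likewise for $Y$. So
the space above has dimension $\sum_\nu\dim U[\nu]\cdot\dim Y[\nu]$. By the
character formula, the set of weights of $Y$ is $\Omega$.
\end{proof}

For $\kappa\in X$, let $\C_{-\ell\kappa}\in\cB_0$ be the one-dimensional module of
weight $-\ell\kappa$. Its double braiding with every object of $\cB_0$ is the
identity, since $\zeta^\ell=1$. Therefore $\cB_0$-colored ribbons may pass freely
through a vertical ribbon colored by $\C_{-\ell\kappa}$. Adding such a ribbon at a
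point outside $\DD$ is thus a well-defined functor, sending $\Dist_U$ to an object
isomorphic to $\Dist_{U\ot\C_{-\ell\kappa}}$.

Pulling $L$ back along this functor and along specialization gives a module
$L_{\kappa,\ell}$ over $\SkCat_{\cA_R}(\Sigma)$, on which $v$ acts by $\zeta$. By
Lemma \ref{lem:L},
\begin{equation}\label{eq:criterion}
L_{\kappa,\ell}(\Delta_\mu)\neq0\iff
\ell\kappa-\nu\in\Omega\ \text{ for some weight $\nu$ of }\Delta_\mu .
\end{equation}

\begin{proposition}\label{prop:lower}
Let $\kappa\in S_g^-$. For infinitely many $\ell$ we have
$L_{\kappa,\ell}(\Delta_\kappa)\neq0$, and $L_{\kappa,\ell}(\Delta_\mu)=0$ for all
dominant $\mu\not\geq\kappa$.
\end{proposition}

\begin{proof}
Let $I$ be as in \eqref{eq:Sminus}. Lemma \ref{lem:polytope} gives
$\kappa\in\Pi_g$. The polytope $\Pi_g$ is the Minkowski sum of the segments
$[-(g-1)\alpha,(g-1)\alpha]$ over $\alpha>0$. Hence
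$\kappa=\sum_{\alpha>0}t_\alpha\alpha$ with $t_\alpha\in\Q$ and
$|t_\alpha|\leq g-1$. Take any $\ell>1$ such that $\ell-1$ is divisible by $6d$ and
by the denominators of all the $t_\alpha$. Then $(\ell-1)\kappa\in\Omega$, so
\eqref{eq:criterion} with $\nu=\kappa$ gives $L_{\kappa,\ell}(\Delta_\kappa)\neq0$.

Now suppose that $\ell\kappa-\nu\in\Omega$ for a weight $\nu$ of $\Delta_\mu$. Then
$\mu\equiv\nu\equiv\ell\kappa\equiv\kappa$ modulo $Q$. For $j\notin I$,
\[
(\ell\kappa-\nu,\varpi_j)\leq(\ell-1)(2g-2)(\rho,\varpi_j)
=(\ell-1)(\kappa,\varpi_j).
\]
Therefore $(\mu,\varpi_j)\geq(\nu,\varpi_j)\geq(\kappa,\varpi_j)$.

Write $\mu-\kappa=\gamma-\gamma'$, where $\gamma$ and $\gamma'$ are nonnegative
integer combinations of disjoint sets of simple roots. We have just shown that the
support $J$ of $\gamma'$ is contained in $I$. For $i\in J$,
\[
\pair{\kappa-\gamma'}{\alpha_i}=\pair{\mu-\gamma}{\alpha_i}\geq0 ,
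\]
so $\kappa-\gamma'$ is dominant for $\Phi_J$. By \eqref{eq:Sminus}, $\kappa$ is
minuscule or zero on each component of $\Phi_J$. Such a weight is minimal among
the dominant weights of $\Phi_J$. Hence $\gamma'=0$ and $\mu\geq\kappa$.
\end{proof}

\subsection{Return to generic $\q$}

\begin{proof}[Proof of Theorem \ref{thm:types}(2)]
Let $F$ be the set of dominant $\mu\not\geq\kappa$. By Lemma \ref{lem:ideal} it
suffices to show that the identity of $\Dist_{V_\kappa}$ is not in $\cJ_F$.

As $v$ is transcendental, $R$ is a subring of $\K$. Applying $-\ot_R\K$ to the
morphism spaces of $\cA_R$ gives a ribbon category equivalent to $\cA$. The skein
relations are generated by multilinearity in the coupons and by the replacement of
a graph in a ball with the coupon to which it evaluates. Both are compatible with
extension of scalars, so the morphism spaces of $\cS$ arise in the same way from
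those of $\SkCat_{\cA_R}(\Sigma)$.

Suppose that the identity lies in $\cJ_F$. Then its class modulo the corresponding
ideal over $R$ is torsion. That is, for some nonzero $f\in R$, the morphism
$f(v)\cdot\id_{\Dist_{\Delta_\kappa}}$ is a sum of morphisms factoring through
objects $\Dist_{\Delta_\mu}$ with $\mu\in F$.

Choose $\ell$ as in Proposition \ref{prop:lower} and so large that
$f(\zeta)\neq0$. The sum acts by zero on $L_{\kappa,\ell}$. But $f(v)\cdot\id$ acts
on the nonzero space $L_{\kappa,\ell}(\Delta_\kappa)$ by $f(\zeta)$. This is a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:polytope}(2)]
Let $M$ be the module given by Theorem \ref{thm:types}(2) for
$\kappa=(2g-2)\rho$. If $\Dist_W$ generates then $M(W)\neq0$. So $W$ contains some
$V_\mu$ with $\mu\geq\kappa$, and $\kappa$ is a weight of $V_\mu$.
\end{proof}

\section{Applications to skein theory}\label{sec:apps}

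\subsection{Embedded surfaces}

\begin{proof}[Proof of Corollary \ref{cor:3mfd}]
Isotope a ribbon graph so that in a collar of $\Sigma_g$ it is the identity of an
object $x\in\cS$. By Theorem \ref{thm:finite} and Lemma \ref{lem:ideal}, $\id_x$ is
a sum of morphisms factoring through objects $\Dist_{V_\lambda}$ with
$\lambda\in S_g$. Substitute this sum in the collar, with the intermediate object
lying on $\Sigma_g$. For the last statement, use Theorem \ref{thm:polytope}(1) in
place of Theorem \ref{thm:finite}.
\end{proof}

\subsection{The cases $G=\GL_N,\SL_N$}

\begin{proof}[Proof of Theorem \ref{thm:typeA}]
We first check two facts.
\begin{enumerate}
\item[(a)] If $n>n_0-N$, then $U_n$ contains every $V_\lambda$ such that
$\lambda\in\Pi_g$ and $\lambda$ has the same class as $U_n$ in $X/Q$.
\item[(b)] If $n<n_0$, then $(2g-2)\rho$ is not a weight of $U_n$.
\end{enumerate}

For $\GL_N$ write $n=kN$. The weight $(2g-2)\rho$ has last coordinate
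$-(g-1)(N-1)=-n_0/N$. Each $\lambda\in X\cap\Pi_g$ has coordinate sum zero and all
coordinates at least $-n_0/N$. In case (a) we have $k\geq n_0/N$, so
$\lambda+(k,\dots,k)$ is a partition of $n$, and Schur--Weyl duality applies. All
weights of $U_n$ have coordinates at least $-k$, which gives (b).

For $\SL_N$, a dominant $\lambda$ corresponds to a partition with fewer than $N$
rows and with $|\lambda|=N(\lambda,\varpi_{N-1})$ boxes. The maximum of
$N(\,\cdot\,,\varpi_{N-1})$ on $\Pi_g$ is $n_0$, attained at $(2g-2)\rho$. In case
(a) we have $|\lambda|\leq n_0<n+N$ and $|\lambda|\equiv n$ modulo $N$. So
$|\lambda|\leq n$, and $V_\lambda\subset V^{\ot n}$. Every weight $\nu$ of
$V^{\ot n}$ satisfies $N(\nu,\varpi_{N-1})\leq n$, which gives (b).

Statements (1) and (2) follow from (a) and Theorem \ref{thm:polytope}(1). Their
failure for $n<n_0$ follows from (b) and Theorem \ref{thm:polytope}(2).

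The image of $\eN$ on $U_n$ is $U_{n-N}$. So the conclusion of (3) says that the
identity of $\Dist_{U_n}$ is a sum of morphisms factoring through
$\Dist_{U_{n-N}}$. For $n>n_0$ this follows from Theorem \ref{thm:polytope}(1),
Lemma \ref{lem:ideal}, and (a) applied to $n-N$.

Finally let $\q$ be generic, and let $M$ be the module of Theorem
\ref{thm:types}(2) for $\kappa=(2g-2)\rho$. Then $M(U_{n_0})\neq0$ by (a), and
$M(U_{n_0-N})=0$ by (b). Hence (3) fails for $n=n_0$.
\end{proof}

\end{document}
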